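# One exponent for all overlaps at the spin glass transition of a directed polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the overlaps of $m\ge2$ copies of a directed polymer in a Gaussian random medium on $\mathbb Z^d$, $d\ge3$, at the transition and on its glassy side. We prove that they are all equal up to constant factors. One exponent therefore describes them, in place of the infinite family suggested by the expansion around $d=2$. For every real order $p>1$ the overlap is $\ell^{-\min\{1,\,d(p-1)/2\}+o(1)}$, where $\ell$ is the smaller of the chain length and the inverse free energy gap. Neither the replica trick nor perturbation theory is used.

PACS numbers: 75.10.Nr, 05.70.Jk, 36.20.Ey

---

A phase that exists only because of disorder has no pure counterpart from which to borrow an order parameter. The mean field theory of spin glasses uses the overlap of two copies of the system [1]. Whether this one quantity suffices in finite dimensions is hard to decide for magnets. A directed polymer in a random medium has a glass transition in $d\ge3$ transverse dimensions, and there the question can be made precise.

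The test is to compare more than two copies. The $m$-overlap $q_m$ is the fraction of their length over which $m$ chains in the same medium all coincide. Near the transition it should vanish as a power $\xi^{-\tau_m}$ of the longitudinal correlation length. Do the exponents $\tau_m$ carry independent information? Mukherji and Bhattacharjee [2] raised this question. Their one loop renormalization group calculation gives

$$\tau_m=(m-1)-\tfrac12(m-1)^2(d-2)+O\big((d-2)^2\big),\tag{1}$$

where $\tau_m$ is their $\beta_m/\nu$, with size exponent $1/2$. From the nonlinear dependence on $m$ they concluded that infinitely many exponents are needed.

In this paper we determine the exponents rigorously for the lattice model in every dimension $d\ge3$, and for every real order $p>1$. The answer is

$$\tau(p)=\min\{1,\ d(p-1)/2\}.\tag{2}$$

The free Gaussian value survives up to $p_c=1+2/d<2$, and beyond it the spectrum is flat. In particular $\tau_m=1$ for all $m\ge2$, so the conclusion of Ref. [2] does not hold for this model.

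A single exponent was known on the Cayley tree [2,3]. In $d=3$ the moments of the end point distribution have been studied numerically [4]. Rigorous work has related the pair overlap to the free energy [5,6] and established localization at fixed low temperature [7,8]. Junk and Lacoin identified the moment threshold $p_c$ at the transition [9–11], and Lacoin showed that the free energy gap vanishes faster than any power [12]. Junk and Lacoin have now bounded the gap between two stretched exponentials [13]. For higher overlaps near the transition we know of no earlier bound better than the elementary $q_2^{m-1}\le q_m\le q_2$, which leaves room for an infinite family. Our proof also establishes, at the level of exponents, a comparison between moment growth and free energy that is left open in Eq. (1.4) of Ref. [13].

The chain is a simple random walk $X$ on $\mathbb Z^d$ started at the origin, with law $P$, expectation $E$, and $\pi_k(y)=P(X_k=y)$. The medium consists of independent standard Gaussian variables $\omega_{k,x}$, with law $\mathbb P$ and average $\mathbb E$. At inverse temperature $\beta$, put $\zeta_{k,x}=e^{\beta\omega_{k,x}-\beta^2/2}$ and

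$$W_t(y)=E\Big[\prod_{k=1}^t\zeta_{k,X_k};\,X_t=y\Big],\qquad W_t=\sum_yW_t(y).\tag{3}$$

The corresponding Gibbs average is $\langle\cdot\rangle_t$. By Jensen's inequality, $g(t)=-\mathbb E\log W_t$ is nondecreasing and subadditive. The gap between the annealed and quenched free energies defines $\xi$ through

$$1/\xi=\lim_t g(t)/t=\inf_t g(t)/t.$$

This gap is continuous and nondecreasing in $\beta$. It vanishes exactly for $\beta\le\beta_c$, with $0<\beta_c<\infty$ [14].

Let $\mu_{k,t}(x)$ be the Gibbs probability of $X_k=x$ for a chain of length $t$. For real $p>1$, define

$$A_p(k,l)=\mathbb E\sum_x\mu_{k,k+l}(x)^p,\qquad q_p(t)=\frac1t\sum_{k=1}^tA_p(k,t-k),\qquad \bar q_p(N)=\frac1N\sum_{t=1}^Nq_p(t).\tag{4}$$

For integer $p=m$, $q_m(t)$ is the lattice form of the overlap of Ref. [2]. The average over lengths avoids assuming that $q_p(t)$ converges. We remove it for the $m$-overlaps at the end.

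Throughout, $\beta\in[\beta_c,\beta_c+1]$. Positive constants $c,C$ may depend on $d$ and on fixed exponents such as $p,m,r,\epsilon,\eta$, but never on $\beta$ or on the lengths. We prove three statements.

(A) *For $p_c<p<m$ and all $N\ge1$,*

$$\bar q_m(N)\le\bar q_p(N)\le C\,\bar q_m(N).\tag{5}$$

(B) *For $p>1$, $\eta>0$ and all $N\ge1$, with $\ell=\min(N,\xi)$,*

$$c\,\ell^{-\tau(p)-\eta}\le\bar q_p(N)\le C\,\ell^{-\tau(p)+\eta}.\tag{6}$$

(C) *For $1<r<p_c$, as $\beta\downarrow\beta_c$,*

$$\gamma_r:=\lim_t t^{-1}\log\mathbb EW_t^r=\xi^{-1+o(1)}.\tag{7}$$

We take one fact about the critical point from the literature (Ref. [10], Corollary 2.11; Ref. [11], Theorem 2.1 and Corollary 2.5):

$$\text{at }\beta=\beta_c,\qquad \sup_t\mathbb EW_t^r<\infty\ \text{ for }1<r<p_c,\qquad \gamma_p>0\ \text{ for }p>p_c.\tag{8}$$

We also use Kahane's inequality [15]. For a centered Gaussian vector $(G_i)$, coefficients $c_i\ge0$ and $p\ge1$, it says that $\mathbb E(\sum_ic_ie^{G_i-\operatorname{Var}G_i/2})^p$ can only increase when the covariances are increased entrywise.

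Our plan is to insert a slab of fresh medium into the middle of the chain. A short slab amplifies $A_p$ unless the Gibbs measure already has a large atom, and this gives (A). The same amplification on a torus controls moments of order below $p_c$ almost up to the length $\xi$. Those moment bounds give (C) and, together with the insertion of a long slab, (B). The idea that moment growth forces atoms appears for the end point in Refs. [7,9]. Here it has to be applied in the bulk, with the rest of the chain attached on both sides.

We begin with a standard estimate for one layer [6]. Let $\nu$ be a finitely supported probability vector and $Y=\sum_x\nu(x)\zeta_{1,x}$. For fixed $1<r\le2$,

$$-\mathbb E\log Y\ \asymp\ 1-\mathbb E\sqrt Y\ \asymp\ \mathbb EY^r-1\ \asymp\ \|\nu\|_2^2,\tag{9}$$

where $\asymp$ means equality up to constant factors. Indeed, Gaussian integration by parts gives

$$\partial_\beta\mathbb E\phi(Y)=\beta\sum_x\nu(x)^2\,\mathbb E[\phi''(Y)\zeta_{1,x}^2].$$

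In each case $\phi''(Y)$ is a multiple of $Y^{-\alpha}$ with $0\le\alpha\le2$. The weight $\zeta_{1,x}^2$ shifts $\omega_{1,x}$ by $2\beta$, which changes $Y$ by a bounded factor. Jensen's inequality gives $1\le\mathbb EY^{-\alpha}\le\mathbb E\zeta^{-\alpha}$. Integrating from $0$ to $\beta$ proves (9).

Next comes the amplification. Write

$$a_p(k)=\sum_y\mathbb EW_k(y)^p,\qquad a_p(0)=1,$$

and fix $p\in(p_c,2]$. Since $\mathbb EW_L^p\le(2L+1)^{d(p-1)}a_p(L)$, Eq. (8) lets us fix $L$ with $a_p(L)\ge128$ at $\beta_c$. By Kahane's inequality the same bound holds for all $\beta\ge\beta_c$.

Let $V(x,y)$ be the partition function from $x$ to $y$ across a slab of $L$ layers. Its mean is $\pi_L(y-x)$. For a deterministic, finitely supported $h\ge0$, put $H=\sum_{x,y}h(x,y)V(x,y)$. There is a constant $\delta_0>0$ such that, whenever every term satisfies $h(x,y)\pi_L(y-x)\le\delta_0\mathbb EH$,

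$$\mathbb E\big[V(x,y)^pH^{-\alpha}\big]\ge(2\,\mathbb EH)^{-\alpha}\,\mathbb EV(x,y)^p\qquad(\alpha\ge0).\tag{10}$$

To see this, tilt the medium with a density proportional to $V(x,y)^p$. Only a bounded number of the variables $V(x',y')$ are affected. By Hölder's inequality, the mean of each grows by at most a constant factor. The tilted mean of $H$ is therefore at most $(1+C\delta_0)\mathbb EH\le2\mathbb EH$. Jensen's inequality under the tilted law gives (10).

Now cut a chain of length $t=k+l$ at time $k$. Let $u(x)=W_k(x)$. Let $v(y)$ be the partition function of the remaining $l$ layers, started at $y$ and with a free end. Define

$$S(e)=\sum_xu(x)v(x+e),\qquad \rho_e(x)=\frac{u(x)v(x+e)}{S(e)},\qquad e\in\mathbb Z^d.$$

The field $v$ is stationary and independent of $u$. Hence $(S(e),\rho_e)$ is stationary in $e$, and for each $e$ it has the law of $(W_t,\mu_{k,t})$. Inserting an independent slab at the cut produces

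$$H=\sum_{x,y}u(x)V(x,y)v(y),$$

which has the law of $W_{t+L}$. Its average over the slab alone, denoted $\mathbb E_V$, is $\bar H=\sum_e\pi_L(e)S(e)$.

To use (10) we need the nearby values of $S$ to be comparable. Insert first a single layer. Then $H/\bar H$ has the form $Y$ of Eq. (9), with $\nu$ a mixture of translates of the $\rho_e$, $|e|=1$. Thus $\mathbb E\log\bar H-\mathbb E\log H\le CA_2(k,l)$. Since $\mathbb E\log S(e)=-g(t)$, this reads

$$g(t+1)-g(t)+\mathbb E\Big[\log\Big(\frac1{2d}\sum_{|e|=1}S(e)\Big)-\frac1{2d}\sum_{|e|=1}\log S(e)\Big]\le CA_2(k,l).\tag{11}$$

Both the increment of $g$ and the bracket are nonnegative. The bracket exceeds a positive constant if two of the $S(e)$ in it have ratio above $2^{1/L}$.

Let $\Lambda$ be the support of $\pi_L$, and let $\mathcal B$ be the event that $S(e)>2S(e')$ for some $e,e'\in\Lambda$. We can pass from $e$ to $e'$ by changing the steps of an $L$-step walk one at a time. Stationarity, (11) and a union bound then give

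$$\mathbb P(\mathcal B)\le C_LA_2(k,l).$$

Choose $\delta\le\delta_0$ with $C_L\delta^{p-1}\le1/2$. Let $\mathcal D$ be the event that $\|\rho_e\|_\infty>\delta$ for some $e\in\Lambda$. The marginal just after the $L$-layer slab is

$$\rho'(y)=H^{-1}\sum_xu(x)V(x,y)v(y).$$

Outside $\mathcal B\cup\mathcal D$, Eq. (10) applies with $h(x,y)=u(x)v(y)$, and $\bar H\le2S(e)$ for every $e\in\Lambda$. Using $(\sum_i x_i)^p\ge\sum_i x_i^p$, we get on this event

$$\mathbb E_V\|\rho'\|_p^p\ge4^{-p}\sum_{e\in\Lambda}\mathbb E[W_L(e)^p]\,\|\rho_e\|_p^p.$$

For any $m>p$, the part excluded by $\mathcal B\cup\mathcal D$ satisfies

$$\mathbb E\big[\|\rho_e\|_p^p;\mathcal B\cup\mathcal D\big]\le\mathbb P(\mathcal D)+\delta^{p-1}\mathbb P(\mathcal B)\le|\Lambda|\delta^{-m}A_m(k,l)+\tfrac12A_p(k,l),$$

where we used $A_2\le A_p$. Since $4^{-p}a_p(L)\ge8$, the last two displays give

$$A_p(k,l)\le\tfrac14A_p(k+L,l)+CA_m(k,l).\tag{12}$$

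Summing over $k+l=t$ yields

$$q_p(t)\le\tfrac12q_p(t+L)+Cq_m(t)\qquad(t\ge L).\tag{13}$$

Sum this over $t\le N$ and use $q_p\le1$. The result is $N\bar q_p(N)\le3L+CN\bar q_m(N)$. The term $3L$ is absorbed because $q_m(1)\ge(2d)^{1-m}$. This proves (A) for $p\le2$, and the case $p>2$ follows from monotonicity in $p$.

Equation (11) also gives $N\bar q_2(N)\ge c[g(N+1)-g(1)]$. Together with $N\bar q_2(N)\ge1/(2d)$ and $g(N+1)\ge N/\xi$, this implies

$$\bar q_2(N)\ge c/\ell.\tag{14}$$

We turn to the moments of order below $p_c$. Our hypothesis at a length $n$ will be

$$\sum_y\mathbb E\sqrt{W_n(y)}\ge e^{-1}.\tag{15}$$

Splitting a chain into $j$ blocks, as in Ref. [16], gives

$$e^{-g(jn)/2}\le\mathbb E\sqrt{W_{jn}}\le\Big(\sum_y\mathbb E\sqrt{W_n(y)}\Big)^j.$$

Letting $j\to\infty$ shows that (15) holds for every $n\le\xi$. The main estimate is the following.

*Fix $1<r<p_c$ and $0<\epsilon<1/10$. Put $\kappa=d(r-1)/2$ and $T=\lfloor n^{1-\epsilon}\rfloor$. There are $n_0$ and $\beta_0>\beta_c$ such that, if $n\ge n_0$, $\beta\in[\beta_c,\beta_0]$ and (15) holds, then*

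$$\gamma_r\le2/T,\qquad\sum_{k=0}^Ta_r(k)\le n^{1-\kappa+\epsilon}.\tag{16}$$

For the proof, choose $p\in(p_c,2]$ so close to $p_c$ that

$$\theta=\frac{r-1}{p-1}\qquad\text{satisfies}\qquad(1-\epsilon)(1-\theta)<1-\kappa.$$

This is possible because $\theta\to\kappa$ as $p\downarrow p_c$. Take $L$ and $\delta_0$ as above for this $p$.

We work on the torus of side $R=\lceil\sqrt n\log n\rceil$. For any initial probability distribution, let $U_k(y)$ be the partition function ending at $(k,y)$. Write

$$U_k=\sum_yU_k(y),\qquad \nu_k(y)=U_k(y)/U_k,\qquad M_k=\mathbb EU_k^r.$$

We write $M_k^0$ when the chain starts at a point and $\bar M_k$ when it starts uniformly. Jensen's inequality gives $M_k\le M_k^0$ and $M^0_{k+j}\le M^0_kM^0_j$.

Consider

$$\Phi_k=U_k^r\|\nu_k\|_p^p=U_k^{r-p}\sum_yU_k(y)^p,$$

and condition on the first $k$ layers. If $\|\nu_k\|_\infty\le\delta_0$, apply (10) with $h(x,y)=U_k(x)$ and $\alpha=p-r$. It shows that the conditional mean of $\Phi_{k+L}$ is at least $4\Phi_k$. If $\|\nu_k\|_\infty>\delta_0$, then after one step of the walk there is still an atom of size $\delta_0/(2d)$. By (9), the conditional mean of $U_{k+1}^r-U_k^r$ is then at least $cU_k^r\ge c\Phi_k$. Combining the two cases,

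$$\mathbb E\Phi_k\le\tfrac14\mathbb E\Phi_{k+L}+C(M_{k+1}-M_k).\tag{17}$$

For real $s\ge2L$, let $z=1-1/s$. Denote the geometric average of a sequence by

$$[F]=s^{-1}\sum_{k\ge0}z^kF_k.$$

We have $z^{-L}\le2$ and $\Phi_k\le U_k^r$. So whenever $[M]<\infty$, Eq. (17) gives $[\mathbb E\Phi]\le C([M]-1)/s$. Also $\|\nu\|_r^r\le(\|\nu\|_p^p)^\theta$ for a probability vector. Hölder's inequality now yields

$$\Big[\sum_y\mathbb EU_k(y)^r\Big]\le C\Big(\frac{[M]-1}{s}\Big)^{\theta}[M]^{1-\theta}.\tag{18}$$

We apply (18) first to the uniform start, and bound both sides in terms of $[M^0]$.

For the left side, time reversal shows that $R^dU_k(y)$, $k\ge1$, is distributed as one weight $\zeta$ times an independent point-to-line partition function of $k-1$ layers. The $k$-layer partition function started from a point is an average of $2d$ variables with this same law. By Jensen's inequality, $\mathbb E(R^dU_k(y))^r\ge M^0_k$. The left side of (18) is therefore at least $R^{-2\kappa}[M^0]$.

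For the right side, let $b_k=\mathbb E\sqrt{U_k}$ for the uniform start. Averaging over translations and using concavity shows that $\mathbb E\sqrt{U_k}\le b_k$ for every start. For the point start we therefore have, for $1\le k\le n$ and large $n$,

$$b_k^{\lfloor n/k\rfloor}\ge\mathbb E\sqrt{U_n}\ge\mathbb E\sqrt{W_n}-P\big(\max_{j\le n}|X_j|_\infty\ge R/2\big)^{1/2}\ge n^{-d-1}.$$

The last step uses (15), which gives $\mathbb E\sqrt{W_n}\ge e^{-1}(2n+1)^{-d}$, and the bound $2de^{-R^2/8n}$ on the exit probability. It follows that

$$1-b_k\le Ck\,\frac{\log n}{n}\qquad\text{for all }k\ge0,\tag{19}$$

the case $k>n$ being trivial.

To convert (19) into a bound on $\bar M$, we stop the martingale at a high level, a device used in Refs. [10,17]. Keep the uniform start. Let $\sigma$ be the first time at which $U_k\ge2$, and set $\psi_k=\mathbb EU_{k\wedge\sigma}^r-1$. Before $\sigma$ we have $U_j^r\le C\sqrt{U_j}$. By (9), the conditional mean increase of $U^r$ in one step is then at most $C$ times the conditional mean decrease of $\sqrt U$. Hence $\psi_k\le C(1-b_k)$.

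Since $U$ is a martingale of mean one, $\psi_k$ is also the mean of $y^r-1-r(y-1)$ at $y=U_{k\wedge\sigma}$. This function is nonnegative, and is at least $cy^r$ for $y\ge2$. Thus $\mathbb E[U_\sigma^r;\sigma\le k]\le C\psi_k$. Restarting the chain at $\sigma$ gives

$$\bar M_k\le1+\psi_k+\sum_{j\le k}\mathbb E[U_j^r;\sigma=j]\,M^0_{k-j}.$$

The geometric average of the convolution is $[M^0]$ times the geometric average of $\mathbb E[U_\sigma^r;\sigma\le k]$. With (19) we conclude that

$$[\bar M]-1\le C\chi\,[M^0],\qquad\chi=\frac{s\log n}{n}.\tag{20}$$

Suppose now that $\chi[M^0]=1$ for some $s\in[2L,T]$. Then (18) and (20) give $R^{-2\kappa}\chi^{-1}\le Cs^{-\theta}$, and so

$$n^{1-\kappa}\le CT^{1-\theta}\log^3n.$$

By the choice of $\theta$, this is impossible for large $n$.

At $s=2L$ we have $\chi[M^0]<1$. Indeed, by (8) there is a fixed $k_0$ with $\mathbb EW_{k_0}^r<e^{k_0/4L}$ at $\beta_c$. By continuity this persists up to some $\beta_0>\beta_c$. For $R>2k_0$ the same bound holds for $M^0_{k_0}$. Submultiplicativity then gives $M^0_k\le Ce^{k/4L}$, so $[M^0]\le C$ at $s=2L$.

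Submultiplicativity also gives $M^0_k\ge(\lim_j(M^0_j)^{1/j})^k$. The power series defining $[M^0]$ therefore diverges at its radius of convergence, and $[M^0]$ is a continuous function of $s$ with values in $[1,\infty]$. Since $\chi[M^0]$ starts below $1$ and cannot equal $1$, we obtain

$$[M^0]\le\frac{n}{T\log n}\le n^\epsilon\qquad\text{at }s=T.$$

Finally, wrapping $\mathbb Z^d$ onto the torus only increases the covariances of the path energies. For the point start, Kahane's inequality and superadditivity of $x^r$ give

$$\mathbb EW_k^r\le M_k^0,\qquad a_r(k)\le\sum_y\mathbb EU_k(y)^r.$$

Finiteness of $[M^0]$ at $s=T$ implies $\gamma_r\le2/T$. Applying (18) to the point start gives $\sum_{k\le T}a_r(k)\le CT^{1-\theta}n^\epsilon$, which is at most $n^{1-\kappa+\epsilon}$ for large $n$. This proves (16).

From here on we take

$$r=1+2(1-\epsilon)/d,$$

and keep the hypotheses of (16). Then $\kappa=1-\epsilon$, $r\ge1+1/d$, and $\sum_{k\le T}a_r(k)\le n^{2\epsilon}$. Inequalities involving $n$ are meant for $n$ large.

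The moment bound limits how often two chains can meet. For $1\le k\le T$, draw two independent chains from the Gibbs measure pinned at $X_k=y$. Let $I_k(y)$ be their thermal mean number of meetings at times $1,\dots,k$. Put $\lambda=n^{-2\epsilon}/4$. Jensen's inequality, followed by an expansion over sets $D$ of meeting times, gives

$$e^{\lambda I_k(y)}\le\sum_{D\subset\{1,\dots,k\}}(e^\lambda-1)^{|D|}\sum_{x_D}\mathsf p(x_D)^2,$$

where $\mathsf p(x_D)$ is the pinned Gibbs probability of passing through the points $x_D$ at the times $D$. Bound $\mathsf p^2$ by $\mathsf p^r$. The quantity $W_k(y)\mathsf p(x_D)$ is a product of independent point-to-point partition functions. Therefore

$$\sum_y\mathbb E\big[W_k(y)^re^{\lambda I_k(y)}\big]\le\sum_{j\ge0}(e^\lambda-1)^j\Big(\sum_{i=0}^Ta_r(i)\Big)^{j+1}\le2n^{2\epsilon}.\tag{21}$$

Expansions in sums of this type are used for the free energy in Refs. [12,13].

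Equation (21) in turn controls the lower tail, by the convexity argument of Talagrand that was adapted to polymers in Ref. [5]. For $\pi_k(y)>0$, put

$$w=w_k(y)=\frac{W_k(y)}{\pi_k(y)},\qquad K=\mathbb E\big[w^re^{\lambda I_k(y)}\big],\qquad I_*=\lambda^{-1}\log(16K).$$

Then $\mathbb Ew=1$ and $1\le K\le2n^{2\epsilon}\pi_k(y)^{-2}$. Also $\mathbb E[w;I_k(y)>I_*]\le16^{-1/r}\le1/4$. The set

$$\mathcal G=\{w\ge1/2,\ I_k(y)\le I_*\}$$

therefore has $\mathbb E[w;\mathcal G]\ge1/4$. Hölder's inequality gives $\mathbb P(\mathcal G)\ge(16K)^{-d}$.

As a function of the finitely many relevant Gaussian variables, $\log w$ is convex, with squared gradient $\beta^2I_k(y)$. Hence

$$\log w\ge-\log2-\beta\sqrt{I_*}\,\operatorname{dist}(\omega,\mathcal G).$$

Gaussian concentration bounds the $L^2$ norm of this distance by $C\sqrt{\log(16K)}$. Writing $\log^-x=\max(0,-\log x)$, we get $\|\log^-w\|_2\le Cn^\epsilon\log(16K)$. Since $\pi_k$ is supported on at most $(2n+1)^d$ points,

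$$\sum_y\pi_k(y)\,\mathbb E\big(\log^-w_k(y)\big)^2\le Cn^{2\epsilon}\log^2n.\tag{22}$$

Jensen's inequality gives $g(k)\le Cn^\epsilon\log n$ for $k\le T$. By subadditivity,

$$g(t)\le C(1+t/T)\,n^\epsilon\log n\qquad\text{for all }t.\tag{23}$$

Statement (C) now follows. Its upper bound is the first part of (16) with $n=\lfloor\xi\rfloor$. For the lower bound, (23) shows that (15) forces $1/\xi\le n^{-1+3\epsilon}$. So for $\beta$ near $\beta_c$, condition (15) fails at $n=\lfloor\xi^{1/(1-3\epsilon)}\rfloor+1$. For that $n$ we have $\mathbb E\sqrt{W_{jn}}\le e^{-j}$. For any $r'>1$, Hölder's inequality and $\mathbb EW_t=1$ give

$$\mathbb EW_t^{r'}\ge(\mathbb E\sqrt{W_t})^{-2(r'-1)}.$$

Thus $\gamma_{r'}\ge2(r'-1)/n$. Letting $\epsilon\downarrow0$ proves (7).

It remains to prove (B). When $\ell$ is bounded, it follows from (14), (A) and monotonicity in $p$. We therefore take $n=\lfloor\ell\rfloor$ large. Then $\xi\ge n$, so $\beta\le\beta_0$ and (15) holds. For any function $\phi$ of the path and the medium, two applications of Jensen's inequality give

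$$\mathbb E\langle\phi\rangle_t\le g(t)+\log\mathbb E\,E\Big[e^\phi\prod_{k\le t}\zeta_{k,X_k}\Big].\tag{24}$$

For the upper bound, divide $[0,t]$ into $\lceil t/T\rceil$ blocks of length at most $T$. In each block evaluate the pinned overlap $I$ between the positions of $X$ at the two ends. Let $\phi$ be $\lambda/2$ times the sum of these overlaps.

Given the positions at the block ends, the Gibbs measure in each block is the pinned one. Convexity of $\|\cdot\|_2^2$ therefore gives $tq_2(t)\le2\lambda^{-1}\mathbb E\langle\phi\rangle_t$. The last expectation in (24) factorizes over the blocks. By $x\le1+x^r$ and (21), each factor obeys

$$\sum_y\mathbb E\big[W_k(y)e^{\lambda I_k(y)/2}\big]\le(2k+1)^d+2n^{2\epsilon}.$$

Together with (23), this gives

$$q_2(t)\le Cn^{3\epsilon}\log n\,\Big(\frac1t+\frac1T\Big),\qquad\bar q_2(N)\le n^{-1+5\epsilon}.\tag{25}$$

By (A), the same bound holds up to a constant for every $p>p_c$. For $p\le p_c$, use Jensen's inequality in the form $\bar q_p\le\bar q_{p'}^{\,(p-1)/(p'-1)}$, with $p'>p_c$ close to $p_c$. This proves the upper bound in (6).

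For $p>p_c$, the lower bound in (6) follows from (14) and (A). For $p\le p_c$ we must show that the chain spreads over a transverse distance not much larger than $\sqrt n$. There are two cases.

Suppose first that $N\le\xi n^{2\epsilon}$. Then $N\le2n^{1+2\epsilon}$, and (23) gives $g(t)\le n^{5\epsilon}$ for $t\le N$. Apply (24) with $\phi=c|X_k|^2/k$, where $c$ is small enough that $Ee^\phi\le C$. We obtain $\mathbb E\langle|X_k|^2\rangle_t\le Cn^{1+7\epsilon}$. A cube of side $Cn^{1/2+4\epsilon}$ thus carries mean Gibbs mass at least $1/2$. Hölder's inequality gives

$$\bar q_p(N)\ge c\,n^{-(1/2+4\epsilon)d(p-1)},$$

as required.

Suppose next that $N>\xi n^{2\epsilon}$, so that $n=\lfloor\xi\rfloor$. Here we show that a widely spread chain could not account for the free energy gap. Choose an integer $J\in[T/2,T]$ with $a_r(J)\le2n^{2\epsilon}/T$, and insert a slab $V$ of $J$ layers at the cut $(k,t-k)$. With $S(e)$ and $\rho_e$ as before, the new partition function is

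$$H=\sum_e\pi_J(e)S(e)Y_e,\qquad Y_e=\sum_x\rho_e(x)\frac{V(x,x+e)}{\pi_J(e)}.$$

Concavity of the logarithm and $\mathbb E\log S(e)=-g(t)$ give

$$g(t+J)-g(t)\le\sum_e\pi_J(e)\,\mathbb E\log^-Y_e.$$

Splitting according to whether $Y_e\ge1/2$, we have

$$\mathbb E\log^-Y_e\le2\,\mathbb E|Y_e-1|+\big(2\,\mathbb E|Y_e-1|\big)^{1/2}\|\log^-Y_e\|_2.$$

The function $(\log^-)^2$ is convex, so $\|\log^-Y_e\|_2\le\|\log^-w_J(e)\|_2$. Equation (22) and the Cauchy–Schwarz inequality yield

$$g(t+J)-g(t)\le Cn^\epsilon\log n\;\Delta^{1/2},\qquad\Delta=\sum_e\pi_J(e)\,\mathbb E|Y_e-1|\le2.\tag{26}$$

To estimate $\Delta$, let $Y_e'$ retain only the slab paths that stay within sup-distance $R$ of their starting point. The discarded paths have total $P$-probability at most $n^{-10}$. Replacing $Y_e-1$ by $Y_e'-\mathbb E_VY_e'$ therefore changes $\Delta$ by at most $2n^{-10}$.

Tile $\mathbb Z^d$ with cubes $Q$ of side $R$, and sort them into $3^d$ classes according to their indices modulo $3$. Within one class, the contributions to $Y_e'$ of starting points in different cubes are independent under $\mathbb E_V$. The contribution of $Q$ has $L^r$ norm at most $\rho_e(Q)\|w_J(e)\|_r$. For independent centered variables and $1\le r\le2$, the von Bahr–Esseen inequality [18] states that $\mathbb E|\sum_iZ_i|^r\le2\sum_i\mathbb E|Z_i|^r$. It gives

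$$\mathbb E_V|Y_e'-\mathbb E_VY_e'|\le C\|w_J(e)\|_r\Big(\max_Q\rho_e(Q)\Big)^{1-1/r}.$$

Only $|e|_\infty\le R$ contributes, and by Hölder's inequality

$$\sum_{|e|_\infty\le R}\pi_J(e)\|w_J(e)\|_r\le\big((2R+1)^{2\kappa}a_r(J)\big)^{1/r}\le Cn^{2\epsilon}\log^2n.$$

Moreover, $1-1/r\ge1/(d+1)$ and $\max_Q\rho_e(Q)^p\le R^{d(p-1)}\|\rho_e\|_p^p$. Substituting these bounds into (26), with $\alpha_p=1/[2p(d+1)]$, we find

$$g(t+J)-g(t)\le n^{-1}+n^{3\epsilon}\big(R^{d(p-1)}A_p(k,t-k)\big)^{\alpha_p}.\tag{27}$$

Average over $k\le t$ and then over $t\le N$. The left side telescopes. By (23) and $N>\xi n^{2\epsilon}$, its average satisfies

$$\frac1N\sum_{j=1}^J\big(g(N+j)-g(j)\big)\ge J\Big(\frac1\xi-\frac{g(J)}N\Big)\ge\frac J{2\xi}\ge\frac{n^{-\epsilon}}{10}.$$

On the right side, concavity allows $A_p$ to be replaced by $\bar q_p(N)$. Therefore

$$\bar q_p(N)\ge R^{-d(p-1)}n^{-5\epsilon/\alpha_p}.$$

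Since $R=\lceil\sqrt n\log n\rceil$ and $\epsilon$ is arbitrary, this completes the proof of (B).

For the $m$-overlaps, the average over lengths can be dropped in the thermodynamic limit. Gaussian integration by parts gives $\partial_\beta g(t)=\beta tq_2(t)$, and $\beta^2/2-g(t)/t$ is convex in $\beta$. Hence, for all but countably many $\beta$, $q_2(t)$ converges to $q_2=\beta^{-1}\partial_\beta(1/\xi)$ [5].

Fix $p\in(p_c,2)$. Equation (13) with $m=2$ gives $\limsup_tq_p(t)\le Cq_2$. For $m>2$, Hölder's inequality gives $q_2(t)\le q_p(t)^aq_m(t)^{1-a}$, where $ap+(1-a)m=2$. Combining these facts with (B), we obtain at all such $\beta$

$$c_m\,q_2\le\liminf_{t\to\infty}q_m(t)\le\limsup_{t\to\infty}q_m(t)\le q_2,\qquad q_2=\xi^{-1+o(1)}\quad(\beta\downarrow\beta_c).\tag{28}$$

The dependence on temperature can now be read off. Theorem 2.9 of Ref. [13] states that, for small $u=\beta-\beta_c>0$,

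$$\exp\big(-C|\log u|^3/u\big)\le1/\xi\le\exp\big(-c(u|\log u|)^{-1/3}\big).$$

By (28), every $m$-overlap obeys the same bounds with different constants. The overlaps have a power law in $\xi$, but none in $\beta-\beta_c$.

Why does the one loop result (1) differ from (2)? The following is an interpretation, and is not used in the proof. Most of the time the chain is spread over about $\xi^{d/2}$ sites, which produces the Gaussian branch of (2). For a fraction of about $1/\xi$ of its length it is held at a single site. Those stretches dominate when $p>p_c$, and a probability of order one remains of order one under any fixed power. A calculation based on the pairwise attraction of $m$ replicas does not register this saturation. Its fixed point is naturally associated with the unbinding of two replicas, which for $d\ge3$ occurs strictly before the glass transition [9,19].

Our results concern the lattice model in integer dimensions, and make no statement about the formal series in $d-2$. We have not determined the limiting ratios $q_m/q_2$, nor removed the $o(1)$ from the exponents. In particular, whether $\gamma_r$ and $1/\xi$ agree up to constant factors remains open. The number of exponents is settled for this transition: in every dimension $d\ge3$, the overlap of two chains fixes the order of magnitude of the overlap of any fixed number of chains.

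---

[1] M. Mézard, G. Parisi and M. A. Virasoro, *Spin Glass Theory and Beyond* (World Scientific, 1987).

[2] S. Mukherji and S. M. Bhattacharjee, *Infinite number of exponents for a spin glass transition*, cond-mat/9602053.

[3] B. Derrida and H. Spohn, J. Stat. Phys. **51**, 817 (1988).

[4] C. Monthus and T. Garel, cond-mat/0701699.

[5] P. Carmona and Y. Hu, Probab. Theory Relat. Fields **124**, 431 (2002).

[6] F. Comets, T. Shiga and N. Yoshida, Bernoulli **9**, 705 (2003).

[7] P. Carmona and Y. Hu, *Strong disorder implies strong localization for directed polymers in a random environment*, math/0601670.

[8] E. Bates and S. Chatterjee, arXiv:1612.03443; S. Chatterjee, arXiv:1806.04220; E. Bates, arXiv:1910.12012. See also *Full-path overlap for directed polymers in strong disorder*, arXiv:2612.47175.

[9] S. Junk and H. Lacoin, *Strong disorder and very strong disorder are equivalent for directed polymers*, arXiv:2402.02562.

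[10] S. Junk and H. Lacoin, *The tail distribution of the partition function for directed polymers in the weak disorder phase*, arXiv:2405.04335.

[11] S. Junk and H. Lacoin, *Coincidence of critical points for directed polymers for general environments and random walks*, arXiv:2502.04113.

[12] H. Lacoin, *The localization transition for the directed polymer in a random environment is smooth*, arXiv:2505.13382.

[13] S. Junk and H. Lacoin, *The near-critical behavior for directed polymers in dimensions $d\ge3$*, arXiv:2612.34815.

[14] F. Comets, *Directed Polymers in Random Environments*, Lecture Notes in Mathematics 2175 (Springer, 2017).

[15] J.-P. Kahane, Ann. Sci. Math. Québec **9**, 105 (1985).

[16] F. Comets and V. Vargas, ALEA **2**, 267 (2006).

[17] S. Junk, arXiv:2202.02907.

[18] B. von Bahr and C.-G. Esseen, Ann. Math. Statist. **36**, 299 (1965).

[19] M. Birkner and R. Sun, arXiv:0807.2752.
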